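\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sr}{\mathsf r}
\newcommand{\sn}{\mathsf n}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ped}{Ped}

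\title[Flows on Kirchberg algebras]{Trace-contracting flows and the classification of flows on Kirchberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha$ be a flow on a unital Kirchberg algebra $A$ in the UCT class, with KMS states at positive inverse temperatures and at no others. Assume that $\alpha$ is equivariantly $\ZZ$-stable and that $A\rtimes_\alpha\R$ is simple in a uniform sense. We prove that $\alpha$ is determined up to cocycle conjugacy by the $K$-theory of $A$ and the dual flow on the cone of traces of $A\rtimes_\alpha\R$, and we find the range of this invariant. There is no restriction on the number of KMS states or on their factor types. The main step is to show that the dual flow has the Rokhlin property. After tensoring with $\ZZ$, the uniformity is automatic for the flows given by positive cocycles on compact topological graphs.
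\end{abstract}

\maketitle

\section{Introduction}

A cocycle $c:E^1\to\R$ on a topological graph produces two flows. One is the flow $\alpha^c$ on $C^*(E)$. The other comes from the free and proper action of $\R$ on the skew product $E\times_c\R$, studied by Deaconu, Kumjian and Quigg in \cite{DKQ}, and it is dual to the first. When $C^*(E)$ is a Kirchberg algebra, $K$-theory determines the algebra. One would like to know what determines the flow.

The basic examples are the quasi-free flows on Cuntz algebras of Kishimoto and Kumjian \cite{KK}. Kishimoto introduced the Rokhlin property for flows in \cite{Ki}, and Szab\'o proved in \cite{Sz} that a Kirchberg algebra has a unique Rokhlin flow. That flow has no KMS states. Szab\'o also classified Rokhlin flows on classifiable $KK$-contractible algebras. In the presence of KMS states, the closest result we know is due to Neagu \cite{Ne}, who classified a generic set of quasi-free flows on $\OO_2$; see also \cite[Problem~LV]{STW}. Each of these has a single KMS state. In general a flow may have KMS states at a continuum of temperatures, with very complicated phase transitions \cite{BEK,ET}.

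In this paper we classify flows with arbitrary phase transitions at positive temperature. The invariant is the \emph{trace flow}, that is, the cone of traces of $A\rtimes_\alpha\R$ with the action of the dual flow. It contracts the cone to zero, and its fixed rays are the KMS states. Our main theorem (Theorems~\ref{main} and~\ref{range}) is the following.

\begin{quote}\itshape
For every unital UCT Kirchberg algebra $A$, the trace flow gives a bijection from the cocycle conjugacy classes of regular flows on $A$ onto the isomorphism classes of contracting flows on cones with a metrizable Choquet simplex as base.
\end{quote}

This is a $C^*$-analogue of the classification of injective factors of type III by the flow of weights \cite{Co1,Ha,Kr}. Regularity (Definition~\ref{regular}) asks for positive temperature, equivariant $\ZZ$-stability, and a uniform version of simplicity of the crossed product. We show that this uniform simplicity is equivalent to the Rokhlin property of the dual flow. We also show that it follows from ordinary simplicity for $\ZZ$-stabilized quasi-free flows with positive generator, in particular for positive cocycles on compact topological graphs.

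The theorems of Connes and Haagerup first give a convex form of the Rokhlin property. We pass from convex combinations to single elements with circular systems, an idea of Haagerup--Thorbj\o rnsen \cite{HT} and Ozawa \cite{Oz}. As in the work of Matui--Sato \cite{MS} and Schafhauser \cite{Sc}, this leaves an obstruction supported on elements of trace zero. The new point is that contraction of traces removes the obstruction by an Eilenberg swindle. The same swindle shows that if two contracting flows $\gamma,\theta$ agree on traces, then $\gamma_t\theta_{-t}$ converges modulo inner automorphisms as $t\to\infty$. We finish with the intertwining of Evans and Kishimoto \cite{EK} and the classification theorem of Gong and Lin.

Section~2 contains the definitions. In section~3 we prove the convex Rokhlin property, and in section~4 we carry out the swindle. The classification is in section~5. Section~6 treats Cuntz--Pimsner algebras, topological graphs and the range of the invariant. Standard facts about ultraproducts are collected in the appendix.

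\section{Flows and their traces}

A \emph{flow} $\theta$ on a $C^*$-algebra $B$ is a point-norm continuous action of $\R$. A \emph{cocycle} is a strictly continuous family of unitary multipliers with $w_{s+t}=w_s\theta_s(w_t)$. A flow is \emph{cocycle conjugate} to $\theta$ if it is conjugate to some $\Ad w_t\circ\theta_t$. The \emph{spectrum} of an element means its Arveson spectrum, which is $\{p\}$ if $\theta_t(b)=e^{ipt}b$.

Unless stated otherwise, $B$ is separable, simple and nuclear, and the cone $T(B)$ of densely defined lower semicontinuous traces is nonzero. The cone has the topology of pointwise convergence on the Pedersen ideal $\Ped(B)$. Fix $0\ne b_0\in\Ped(B)_+$. Then $T_1=\{\tau:\tau(b_0)=1\}$ is a metrizable Choquet simplex and a base of $T(B)$. We write $d_\tau$ for the dimension function of $\tau$. A flow $\theta$ acts continuously on $T(B)$ by $\tau\mapsto\tau\circ\theta_t$, hence with at most exponential growth.

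\begin{definition}
The flow $\theta$ is \emph{contracting} if $\sup_{\tau\in T_1}\tau(\theta_t(b_0))\to0$ as $t\to+\infty$. We use the same word for continuous linear flows on any cone with a compact base.
\end{definition}

The supremum is submultiplicative in $t$, so there are then $K,\beta_0>0$ with
\begin{equation}\label{decay}
\tau(\theta_t(b_0))\le Ke^{-\beta_0t}\qquad(\tau\in T_1,\ t\ge0).
\end{equation}
Since $\theta_t$ acts trivially on $K_0(B)$, the pairing of $K_0(B)$ with $T(B)$ vanishes, and $B$ is stably projectionless.

\begin{example}\label{dual}
Let $\alpha$ be a flow on a unital separable nuclear algebra $A$, and suppose that $B=A\rtimes_\alpha\R$ is simple. Write the canonical unitaries as $e^{isH}$. The dual flow $\theta$ fixes $A$ and sends $g(H)$ to $g(H+t)$. The traces with $\tau\circ\theta_t=e^{-\beta t}\tau$ for all $t$ are the multiples of
\begin{equation}\label{kms}
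\tau_{\beta,\varphi}(ag(H))=\varphi(a)\int g(h)e^{\beta h}\,dh\qquad(a\in A,\ g\in C_c(\R)),
\end{equation}
where $\varphi$ is a KMS$_\beta$ state \cite{KK,Th}. For $\beta=0$ this means an invariant tracial state.

Suppose that KMS states exist and all have $\beta>0$. Then $\theta$ is contracting. Indeed, let $\lambda$ be the spectral radius of $\theta_1$ on the continuous linear functions on $T(B)$. By Krein's theorem there is $\tau\ne0$ with $\tau\circ\theta_1=\lambda\tau$. The trace $\int_0^1\lambda^{-t}\tau\circ\theta_t\,dt$ is scaled by $\lambda^t$, so $\lambda<1$.
\end{example}

Fix a free ultrafilter $\omega$. Let $C=C(\Omega,B)$, where $\Omega$ is a point or $[0,1]$. A \emph{limit trace} on an ultraproduct $\prod_\omega M_{k_n}(C)$ is a lower semicontinuous trace of the form
\[
\tau_\omega(a)=\sup_{\eps>0}\lim_{n\to\omega}\tau_n\bigl((a_n(s_n)-\eps)_+\bigr)\qquad(a\ge0),
\]
where $\tau_n\in T_1$, $s_n\in\Omega$, and traces are extended to matrices without normalization. An element $a$ is \emph{null} if all limit traces vanish on $a^*a$. The null elements form a closed ideal. A positive element is \emph{tracially full} if no limit trace vanishes on it. Thus a positive $a$ is null if and only if
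\[
\lim_{n\to\omega}\ \sup_{\tau\in T_1,\,s\in\Omega}d_\tau\bigl((a_n(s)-\eps)_+\bigr)=0\qquad\text{for all }\eps>0,
\]
and is tracially full if and only if the corresponding limit of infima is positive for some $\eps$.

Let $B_{\omega,\theta}\subset B_\omega$ consist of the classes of sequences with
\[
\lim_{\delta\to0}\lim_{n\to\omega}\max_{|t|\le\delta}\|\theta_t(b_n)-b_n\|=0.
\]
It is a $C^*$-algebra containing $B$, and $\theta$ induces a flow on it.

\begin{definition}
A flow $\theta$ on $B$ is
\begin{enumerate}
\item \emph{equivariantly $\ZZ$-stable} if it is cocycle conjugate to $\theta\otimes\id_\ZZ$, where $\ZZ$ is the Jiang--Su algebra;
\item \emph{uniformly simple} if the closed ideal of $B_{\omega,\theta}$ generated by any tracially full element contains $B$;
\item \emph{Rokhlin} if for each $P>0$ the inclusion $B\subset B_{\omega,\theta}$ extends to an equivariant homomorphism of $C(\R/P\Z,B)$, with the flow $f\mapsto\theta_t(f(\cdot-t))$.
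\end{enumerate}
\end{definition}

Condition (3) is the usual Rokhlin property \cite{Ki,Sz}. For $\ZZ$-stable $B$, condition (2) with $B_\omega$ in place of $B_{\omega,\theta}$ always holds (Lemma~\ref{comparison}). So (2) only asks that the elements witnessing simplicity can be chosen with equicontinuous orbits.

\begin{definition}\label{regular}
A flow $\alpha$ on a unital Kirchberg algebra $A$ is \emph{regular} if it has KMS states, all with $\beta>0$, it is cocycle conjugate to $\alpha\otimes\id_\ZZ$, the algebra $A\rtimes_\alpha\R$ is simple, and the dual flow is uniformly simple. Its \emph{trace flow} is the action of the dual flow on $T(A\rtimes_\alpha\R)$.
\end{definition}

\section{The convex Rokhlin property}

In this section $\theta$ is a contracting flow on $B$. For a finite family $\xi=(\xi_i)$ in a $C^*$-algebra, put
\[
\Phi_\xi(b)=\sum_i\xi_i^*b\xi_i,\qquad\Psi_\xi(b)=\sum_i\xi_ib\xi_i^*.
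\]
Its column and row norms are $\|\xi\|_c=\|\Phi_\xi(1)\|^{1/2}$ and $\|\xi\|_r=\|\Psi_\xi(1)\|^{1/2}$. We call $\xi$ \emph{contractive} if both are at most $1$. Suppose that $\xi$ is contractive and that $(\Phi_\xi,\Psi_\xi)$ is pointwise close to $(\phi,\phi^{-1})$ for an automorphism $\phi$. Expanding the squares shows that $b\xi-\xi\phi(b)$ is then small in both norms.

\begin{definition}
The flow $\theta$ has the \emph{convex Rokhlin property} if, for all $p\in\R$ and $\delta>0$, the pair $(\id,\id)$ is a point-norm limit of pairs $(\Phi_\xi,\Psi_\xi)$, where $\xi$ is a contractive family in $B$ with spectrum in $[p-\delta,p+\delta]$.
\end{definition}

The pairs $(\Phi_\xi,\Psi_\xi)$ form a convex cone, so we can study their limits in von Neumann algebras. Let $N=\pi(B)''$ for a nondegenerate representation on a separable Hilbert space. Let $z_N$ be the supremum of the supports of the normal traces on $N$ that are finite on $\Ped(B)$. Then $z_NN$ has a faithful trace of this kind. We begin with a statement that does not involve the flow.

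\begin{lemma}\label{plain}
If $\phi\in\Aut(B)$ fixes every trace, then $(\phi,\phi^{-1})$ is a point-norm limit of pairs $(\Phi_\xi,\Psi_\xi)$ with $\xi$ contractive.
\end{lemma}

\begin{proof}
Contractivity can be arranged afterwards: replace $\xi_i$ by $e\xi_i\phi(e)$, with $e$ from an approximate unit, and rescale slightly. By the theorems of Hahn--Banach and Kaplansky, it suffices to approximate $(\phi,\phi^{-1})$ ultraweakly by families in each $N$ as above. We may assume $z_N=1$ or $z_N=0$.

If $z_N=1$, then $\phi$ extends to an automorphism of $N$ fixing the center and a faithful trace. By \cite{Co1}, a finite subset of $\Ped(B)$ is close in $2$-norm to a finite-dimensional subalgebra with unit of finite trace. On this subalgebra $\phi$ is implemented by a partial isometry, which is the required family.

If $z_N=0$, take $a,c$ from Lemma~\ref{excision}. The projection $1_{\{1\}}(a)$ has central support $1$. It is properly infinite, since a finite central summand would give a normal trace finite on $\Ped(B)$. So there are isometries $v_k\in N$ with orthogonal ranges and $av_k=v_k$. Lemma~\ref{excision}, applied to $v_k\phi(c)^{1/2}$, gives $s_k$ with $s_k^*bs_k\approx\phi(b)$ on a given finite set, and $s_k^*\to0$ strongly. Thus $(\phi,0)$ is a limit. Taking adjoints in the same statement for $\phi^{-1}$ gives $(0,\phi^{-1})$, and we add the two.
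\end{proof}

We call $N$ a \emph{completion} if $\theta$ extends to a continuous flow on $N$. Every separable representation $\pi$ gives a completion, generated by $\int^\oplus\pi\circ\theta_t\,dt$. For a compact $I\subset\R$, there is $k\in L^1(\R)$ such that $b=\int k(t)\theta_t(b)\,dt$ whenever $b$ has spectrum in $I$. On such elements, therefore, every $\pi$-normal functional agrees with a normal functional of this completion.

\begin{lemma}\label{tracial}
Let $N$ be a completion, $p\in\R$ and $\delta>0$. There are contractions $u_n\in B$ with spectrum in $[p-\delta,p+\delta]$ such that $u_n^*bu_n\to z_Nb$ and $u_nbu_n^*\to z_Nb$ strongly, for all $b\in\tilde B$.
\end{lemma}

\begin{proof}
It is enough to find contractions in $N$ with these limits and with $\theta_t(u_n)-e^{ipt}u_n\to0$ $*$-strongly for all $t$. We can then apply Kaplansky's theorem and convolve with $e^{-ipt}$ times a Fej\'er kernel. Since $z_N$ is invariant, we may assume $z_N=1$.

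Next disintegrate $N$ over the invariant part of its center. If the lemma holds in almost every fiber, then approximate solutions with spectrum within $1/n$ of $p$ can be taken from a countable subset of $B$, and patched along a measurable partition of the base. So we may assume that the flow on the center is ergodic.

Suppose that this flow is essentially free. It has cross-sections with all gaps at least $L$, for any $L$ \cite{Ku}. For a given probability measure in the measure class, some translate of such a section has $\sqrt L$-neighborhood of measure $O(L^{-1/2})$. Hence there are central unitaries which satisfy the eigenvalue equation for $|t|\le\sqrt L$ off a set of small measure.

Otherwise some $\theta_P$, $P>0$, is trivial on the center. Let $\tau$ be a faithful normal trace, finite on $\Ped(B)$. The derivative of $\tau\circ\theta_P$ with respect to $\tau$ does not depend on $\tau$, so it is invariant and equals a scalar $e^{-\beta P}$. Then $\int_0^Pe^{\beta t}\tau\circ\theta_t\,dt$ is scaled by $e^{-\beta t}$, and $\beta>0$ by \eqref{decay}. By \cite[Chapter~XII]{Ta}, after rescaling time, $(N,\theta)$ is the continuous core of an injective factor of type III$_\lambda$, $0<\lambda\le1$. By \cite{Co1,Ha} this factor is an infinite tensor product of matrix algebras. For a product state, the modular automorphism $\sigma_s$ is implemented on the first $n$ tensor factors by a unitary $v_n$ in the centralizer. If $\lambda_s$ are the canonical unitaries of the core, then $v_n^*\lambda_s$ are asymptotically central eigenvectors of $\theta$. A suitable $s$ gives the eigenvalue $p$.
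\end{proof}

We will split elements into pieces of narrow spectrum. Let $g$ be a Schwartz function with $\|g\|_2=1$, and put $a[q]=\int g(t)e^{-iqt}\theta_t(a)\,dt$. For a bounded linear map $\Lambda$ into a $C^*$-algebra, Plancherel's theorem for Hilbert modules gives
\begin{equation}\label{plancherel}
\frac1{2\pi}\int\Lambda(a[q])^*\,b\,\Lambda(a[q])\,dq=\int|g(t)|^2\Lambda(\theta_t(a))^*\,b\,\Lambda(\theta_t(a))\,dt,
\end{equation}
and likewise with the adjoints on the right. The integrals converge in norm, so the left side is a limit of finite Riemann sums.

\begin{theorem}\label{convex}
A contracting, uniformly simple flow has the convex Rokhlin property.
\end{theorem}

\begin{proof}
Fix $p$ and $\delta$. In the first two steps, $N$ is a completion with $z_N=0$ and $\mu$ is a faithful normal state on $N$.

\step1 For each rational $q$ there are contractive families $\xi^{q,n}$, with spectrum within $\delta$ of $p-q$, such that
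\[
\mu(\Psi_{\xi^{q,n}}(1))\to0,\qquad\bigl((\Phi_{\xi^{q,n}}(b)-b)c\bigr)_n\text{ is null for all }b,c\in B.
\]
To see this, take finitely many $b$ of compact spectrum and finitely many $c\in\Ped(B)$. For a contraction $u$ with the stated spectrum, consider the continuous affine function
\[
F_u(\tau)=\mu(uu^*)+\sum_{b,c}\tau\bigl(c^*|u^*bu-b|^2c\bigr),\qquad\tau\in T_1.
\]
The completion $N_\tau$ obtained from the representation of $\tau$ has the faithful trace $\int e^{-t^2}\tau\circ\theta_t\,dt$, which is finite on $\Ped(B)$. So it is disjoint from $N$, and Lemma~\ref{tracial} for $N_\tau\oplus N$ gives $\inf_uF_u(\tau)=0$. By the minimax theorem, some convex combination $\sum\lambda_jF_{u_j}$ is uniformly small on $T_1$. Since $y\mapsto y^*y$ is convex, the families $(\lambda_j^{1/2}u_j)$ do what we want.

\step2 Let $\FF\subset B$ be finite. We find families $\xi$, with spectrum within $2\delta$ of $p$, such that $\Phi_\xi$ is as close as we like to $\id$ on $\FF$ while $\Psi_\xi$ tends to $0$ in $N$.

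Choose $g$ with Fourier transform supported in $[-\delta,\delta]$, and $R$ such that $|g|^2$ has almost all its mass in $[-R,R]$. The null elements of Step~1 lie in $B_{\omega,\theta}$. By Lemma~\ref{units}, there is a null invariant positive contraction $e\in B_{\omega,\theta}\cap B'$ acting as a unit on all of them. Apply Lemma~\ref{excision} to the set $\theta_{[-R,R]}(\FF)$. The element $f=a_0(1-e)$ is tracially full. By uniform simplicity, $c$ is approximated by finite sums $\sum r_l^*r_l$ with $r_l\in f^{1/2}B_{\omega,\theta}$. We obtain a finite family $s$ in the invariant subspace $\overline{(1-e)BB_{\omega,\theta}}$, with $\|s\|_c\le2$ and $\Phi_s\approx\id$ on $\theta_{[-R,R]}(\FF)$.

By \eqref{plancherel}, there are finitely many rationals $q$ and weights $\lambda_q>0$ with $\sum_q\lambda_q\Phi_{s[q]}\approx\id$ on $\FF$. Represent $s$ by bounded families $(s_l^n)_l$ in $B$, and put
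\[
\xi^n=\bigl(\lambda_q^{1/2}\,\xi_j^{q,n}\,s_l^n[q]\bigr)_{q,j,l}.
\]
The spectrum is within $2\delta$ of $p$. By the choice of $e$, the sequence $\Phi_{\xi^n}(b)$ represents $\sum_q\lambda_q\Phi_{s[q]}(b)$. Also $\Psi_{\xi^n}(1)$ is at most a constant times $\sum_q\Psi_{\xi^{q,n}}(1)$, so it tends to $0$ strongly in $N$.

\step3 Let $N$ be any completion. Lemma~\ref{tracial} approximates the pair $(z_N\id,z_N\id)$. Step~2 approximates $((1-z_N)\id,0)$, and the adjoints of the families for $-p$ approximate $(0,(1-z_N)\id)$. So $(\id,\id)$ is a point-ultraweak limit of pairs given by families in $N$ with spectrum within $2\delta$ of $p$. By Kaplansky's theorem and convolution, we can use families in $B$ with spectrum within $3\delta$ of $p$.

If $b$ has compact spectrum, then all the elements $\Phi_\xi(b)$, $\Psi_\xi(b)$ have spectrum in one compact set. On these, any finitely many functionals on $B$ agree with normal functionals of some completion. The Hahn--Banach theorem now gives approximation in norm on the elements of compact spectrum. Finally we obtain contractivity as in Lemma~\ref{plain}, using an approximate unit with spectrum in $[-\delta,\delta]$. Since $\delta$ was arbitrary, we are done.
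\end{proof}

\section{Intertwiners}

We work in two settings at once. In both, $\theta$ is contracting.
\begin{itemize}
\item In the \emph{plain} setting, $B$ is $\ZZ$-stable and $C=C([0,1],B)$. An \emph{object} $x$ is a sequence of homomorphisms $x_n:B\to M_{k_n}(C)$.
\item In the \emph{equivariant} setting, $\theta$ is equivariantly $\ZZ$-stable and has the convex Rokhlin property, and $C=B$. An object also includes norm-continuous cocycles $w^n$ in $M_{k_n}(\tilde B)$ with $w^n_t\theta_t(x_n(b))w_t^{n*}-x_n(\theta_t(b))\to0$.
\end{itemize}
Here and below, limits are taken along $\omega$, for each $b\in B$, uniformly for $|t|\le1$. An object is \emph{basic} if $k_n=1$ and $x_n$ is, at each point of $\Omega$, an automorphism fixing every trace.

A \emph{morphism} $v:x\to y$ is a bounded sequence of rectangular matrices over $M(C)$ with $v_nx_n(b)-y_n(b)v_n\to0$. In the equivariant setting we also require
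\[
(\Theta_t(v_n)-v_n)x_n(b)\to0,\qquad\Theta_t(v_n):=\tilde w^n_t\theta_t(v_n)w_t^{n*},
\]
where $\tilde w^n$ are the cocycles of $y$. We identify $v$ with $0$ if $v_nx_n(b)\to0$. This gives a $C^*$-category with direct sums.

A morphism is \emph{null} if all $vx(b)$ are null, and an object is null if its identity is. We write $\equiv$ for equality modulo the ideal of null morphisms. A contraction $v$ with $v^*v\equiv1$ and $vv^*\equiv1$ is a \emph{tracial unitary}. By Lemma~\ref{circular}, there are unital homomorphisms $\kappa:\ZZ\to\End(x)$ whose $n$-th terms are as central as we please.

\begin{lemma}\label{single}
Let $q\in\End(x)$ be a positive contraction, $q'\in\End(y)$ and $0<\rho<1$. Suppose that $a^n$ are finite families of matrices over $C$ with $\|a^n\|_c\le1$ and $\|a^n\|_r\le\rho$, such that $(\Phi_{a^n}(1)-q_n)x_n(b)\to0$ and, in both norms,
\[
y_n(b)a^n-a^nx_n(b)\to0,\qquad q'_na^nx_n(b)\to0.
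\]
Then there is $v:x\to y$ with $q'v=0$ and $v^*v=f(q)$, where $f:[0,1]\to[0,1]$ is continuous and $f(1)=1$.
\end{lemma}

\begin{proof}
In the equivariant setting we first arrange that $\Theta_t(a^n)-a^n\to0$ in both norms. The families $\Theta_t(a^n)$ satisfy the hypotheses uniformly for $t$ in compact sets. Form $a^n[p]$ using $\Theta$ and the function $g_n(t)=L_n^{-1/2}g(t/L_n)$, where $L_n\to\infty$ slowly. By \eqref{plancherel}, the family $(\lambda_p^{1/2}a_i^n[p])_{p,i}$ given by a fine enough Riemann sum satisfies the hypotheses up to errors tending to $0$. Again by Plancherel's theorem, both norms of
\[
\bigl(\lambda_p^{1/2}(\Theta_t(a_i^n[p])-e^{ipt}a_i^n[p])\bigr)_{p,i}
\]
are at most $\|g_n(\cdot-t)-g_n\|_2+o(1)$, which tends to $0$.

For fixed $n$ and each of the finitely many $p$, take a family $\xi^p$ from the convex Rokhlin property, with spectrum very near $-p$. We can make it commute, as nearly as we like and in both norms, with all the data at stage $n$, and make $\Phi_{\xi^p}$ and $\Psi_{\xi^p}$ nearly fix those data. Then the family $(\lambda_p^{1/2}a_i^n[p]\xi^p_j)_{p,i,j}$ satisfies the same estimates and is asymptotically invariant. We rename it $a^n$ and increase $\rho$ slightly.

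In either setting, let $c_i=\ell_i+\ell_i'^*$ be as in Lemma~\ref{circular}, and put $S_n=\sum_ia_i^n\otimes c_i$. For any family $d$ we have $\|\sum d_i\otimes c_i\|\le\|d\|_c+\|d\|_r$. So $(S_n)$ is bounded and satisfies the relations of a morphism, and $q'_nS_nx_n(b)\to0$. Moreover $S_n=L+L'$, where $L^*L=\Phi_{a^n}(1)$ and $\|L'\|\le\rho$. Hence
\[
S_n^*S_n\ge(1-\rho)L^*L-(\rho^{-1}-1)L'^*L'\ge(1-\rho)(\Phi_{a^n}(1)-\rho).
\]
Lemma~\ref{circular} transfers these relations to matrices over $C$, with errors tending to $0$. We get $S:x\to y$ with $q'S=0$ and $S^*S\ge(1-\rho)(q-\rho)$.

Choose $f$ vanishing on a neighborhood of $[0,\rho]$, with $f(1)=1$. Then $f(q)S^*Sf(q)$ lies between two positive multiples of $f(q)^2$. If $W$ is the polar part of $Sf(q)$, it follows that $v=Wf(q)^{1/2}$ is a morphism, and it has the required properties.
\end{proof}

The second part of the next lemma is a form of property (SI) from \cite{MS}.

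\begin{lemma}\label{SI}
Let $x$ be a basic object.
\begin{enumerate}
\item If $y$ is basic, there is a tracial unitary $x\to y$.
\item Let $\sr$ be any object, and let $e\in\End(\sr)$ and $e'\in\End(x)$ be null and positive. There is a contraction $s:\sr\to x$ with $s^*se=e$ and $e's=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lemma~\ref{plain} and a partition of unity on $\Omega$ give contractive families $a^n$ with $\Phi_{a^n}\circ y_n-x_n\to0$ and $\Psi_{a^n}\circ x_n-y_n\to0$. Take a positive contraction $z\ne1$ in $\ZZ$ whose spectral measure has mass at least $1-\eps$ at $1$. By the Dixmier property \cite{HZ}, there are unitaries $u_1,\dots,u_m\in\ZZ$ with $\|m^{-1}\sum u_lzu_l^*\|<1$. Apply Lemma~\ref{single} to the families $(m^{-1/2}a_i^n\kappa(u_lz^{1/2})_n)_{i,l}$. We get $v$ with $v^*v=\kappa(f(z))$.

For $b\in\Ped(B)_+$ and a limit trace $\tau_\omega$, the functional $\tau_\omega(x(b)\kappa(\cdot))$ is a multiple of the trace of $\ZZ$. Since $\tau_\omega(y(b))=\tau_\omega(x(b))<\infty$,
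\[
\tau_\omega\bigl(y(b)(1-vv^*)\bigr)=\tau_\omega\bigl(x(b)(1-v^*v)\bigr)\le\eps\sup_{\tau\in T_1}\tau(b).
\]
A diagonal argument finishes the proof.

(2) Functional calculus and a diagonal argument give null positive contractions $q,q''$ with $qe=e$ and $q''e'=e'$. Choose $\kappa$ commuting with $q''$, and orthogonal nonzero $z_1,z_2\in\ZZ_+$. In the notation of Lemma~\ref{excision}, the elements $x(a_0)(1-q'')\kappa(z_i)$ are tracially full and $\sr(c)q$ is null. Lemmas~\ref{comparison} and~\ref{excision} and a diagonal argument give $s_1,s_2$ in the ultraproduct with
\[
s_i^*s_i\le q,\qquad s_i^*x(b)s_i=\sr(b)q,\qquad s_1^*s_2=0,\qquad e's_i=0.
\]
The first two relations imply $x(b)s_i=s_i\sr(b)$. Apply Lemma~\ref{single} to the family $2^{-1/2}(s_1,s_2)$, with $q'=e'$.
\end{proof}

Here is the cancellation principle behind the swindle.

\begin{proposition}\label{swindle}
Let $x$ be basic, and let $v:x\to y$ and $V:\sX\to\sY$ be tracial unitaries. Suppose that there are null objects $x',y',\sn$ and unitaries
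\[
\sigma:x\oplus\sX\to\sX\oplus x',\qquad\sigma':y\oplus\sY\to\sY\oplus y',\qquad x'\oplus\sn\to y'\oplus\sn,
\]
with $\sigma'(v\oplus V)\sigma^*\equiv V\oplus0$. Then there is a unitary $x\to y$.
\end{proposition}

\begin{proof}
The morphism $V\oplus V^*$ is congruent to the unitary
\[
\begin{pmatrix}V&-(1-VV^*)^{1/2}\\(1-V^*V)^{1/2}&V^*\end{pmatrix},
\]
and $0:x'\oplus\sn\to y'\oplus\sn$ is congruent to a unitary by hypothesis. Using $\sigma$ and $\sigma'$, we see that $v\oplus V\oplus V^*\oplus1_\sn$ is congruent to a unitary. Composing with the inverse of the displayed matrix gives a unitary $U:x\oplus\sr\to y\oplus\sr$ with $U\equiv v\oplus1$, where $\sr=\sX\oplus\sY\oplus\sn$.

Replace $v$ by $U_{11}$ and put $Q=U-(v\oplus1)$. By Lemma~\ref{SI}(2), there is a contraction $s:\sr\to x$ such that $v^*vs=s$ and $s^*s$ is a two-sided unit for $U_{22}-1$. Unitarity of $U$ then gives
\[
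U_{21}s=0,\qquad s^*v^*U_{12}=0,\qquad s^*sU_{21}=U_{21},\qquad U_{12}s^*s=U_{12}.
\]
Consider the unitary
\[
R=\begin{pmatrix}(1-ss^*)^{1/2}&s\\-s^*&(1-s^*s)^{1/2}\end{pmatrix}\in\End(x\oplus\sr),
\]
and define $R'\in\End(y\oplus\sr)$ in the same way from $vs$. We have $R'(v\oplus1)=(v\oplus1)R$. By the relations above, the second row of $R'Q$ and the second column of $QR^*$ vanish. So $R'UR^*=(v\oplus1)+R'QR^*$ has the form $u\oplus1$, and $u:x\to y$ is unitary.
\end{proof}

We apply this once in each setting.

\begin{theorem}\label{cocycles}
In the equivariant setting, let $w^{n,j}$, $0\le j\le l_n$, be norm-continuous cocycles in $\tilde B$ with $w^{n,0}=1$. Suppose that, uniformly in $j$,
\[
[w_t^{n,j},b]\to0,\qquad w_t^{n,j+1}-w_t^{n,j}\to0.
\]
Then there is a unitary from $x=(\id,1)$ to $y=(\id,w^{n,l_n})$.
\end{theorem}

\begin{proof}
Take a tracial unitary $v:x\to y$. Write $\theta_sx$ for the result of applying $\theta_s$ to both the homomorphisms and the cocycles of an object $x$. Let $\delta_n\to0$, and choose integers $m_n$ with $(l_n+1)e^{-\beta_0m_n\delta_n}\to0$. Suppressing $n$, put
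\[
\sX=\bigoplus_{0<j<m}\theta_{j\delta}x,\qquad x'=\theta_{m\delta}x,\qquad V=\bigoplus_{0<j<m}\theta_{j\delta}(v),
\]
and define $\sY,y'$ in the same way from $y$. These are objects and a morphism, because automorphisms are isometric.

For a positive $e\in B$, \eqref{decay} gives
\[
\sup_{\tau\in T_1}d_\tau\Bigl(\bigoplus_{0<j<m}(\theta_{j\delta}(e)-\eps)_+\Bigr)\le\frac K{\beta_0\delta}\sup_{\tau\in T_1}d_\tau((e-\eps)_+).
\]
Apply this to $e=b^*(1-v_n^*v_n)b$ and $e=b^*(1-v_nv_n^*)b$, for countably many $b$ and $\eps$. If $\delta_n\to0$ slowly enough, we find that $V$ is a tracial unitary.

For any cocycle $w$ we have $\theta_\delta(w_t)\theta_t(w_\delta^*)w_t^*=w_\delta^*$. Since $\delta_n\to0$, the unitaries $w_\delta^*$ therefore form a morphism from an object with cocycles $w$ to its image under $\theta_\delta$. The direct sums of the $\theta_{j\delta}(w_\delta^*)$, $0\le j<m$, for $x$ and for $y$ define $\sigma$ and $\sigma'$. Invariance of $v$ gives $\sigma'(v\oplus V)\sigma^*=V\oplus\theta_{m\delta}(v)$.

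Finally let $\sn=\theta_{m\delta}\bigoplus_{0<j<l_n}(\id,w^{n,j})$. By \eqref{decay}, the objects $x',y',\sn$ are null. Since consecutive cocycles are close, the identity matrices form a unitary $x'\oplus\sn\to\sn\oplus y'$. Proposition~\ref{swindle} applies.
\end{proof}

\begin{theorem}\label{rokhlin}
A contracting, equivariantly $\ZZ$-stable flow on $B$ is uniformly simple if and only if it is Rokhlin.
\end{theorem}

\begin{proof}
Suppose that $\theta$ is uniformly simple. By Theorem~\ref{convex}, we may apply Theorem~\ref{cocycles} to $w_t^{n,j}=e^{2\pi itj/(nP)}$, $0\le j\le n$. We get a central sequence $v$ which, after multiplication by elements of $B$, is unitary and satisfies $\theta_t(v)=e^{-2\pi it/P}v$. Identifying $\R/P\Z$ with the unit circle, $f\otimes b\mapsto f(v)b$ is the required homomorphism.

Conversely, suppose that $\theta$ is Rokhlin. Let $f\in B_{\omega,\theta}$ be tracially full and $b\in B_+$. By Lemma~\ref{comparison}, $b\approx\sum_ir_i^*fr_i$ with finitely many $r_i\in B_\omega$. Extend the functions
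\[
\sin(\pi s/P)\,\theta_s(r_{i,n})\ \text{ on }[0,P],\qquad\cos(\pi s/P)\,\theta_s(r_{i,n})\ \text{ on }[-P/2,P/2]
\]
periodically. Their orbits in $C(\R/P\Z,B)$ are Lipschitz, uniformly in $n$. For small $P$ they satisfy nearly the same relation as the $r_{i,n}$, since $\theta_s(f)\approx f$ and $\theta_s(b)\approx b$. Mapping them to $B_{\omega,\theta}$ and choosing a suitable term for each $n$, we find that $b$ is close to the ideal generated by $f$.
\end{proof}

\begin{theorem}\label{wave}
Let $B$ be $\ZZ$-stable, and let $\theta,\gamma$ be contracting flows with the same action on $T(B)$. Put $\phi_t=\gamma_t\theta_{-t}$, and let $t_n\le t_n'$ with $t_n\to\infty$. In the plain setting, there is a unitary between the objects $x_n(s)=\phi_{t_n}$ and $y_n(s)=\phi_{t_n'+s}$, $s\in[0,1]$.
\end{theorem}

\begin{proof}
Choose $\delta_n\to0$ such that $m_n=t_n'/\delta_n$ is an integer and $e^{-\beta_0t_n}/\delta_n\to0$. This time we compose on the other side:
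\[
\sX=\bigoplus_{0<j<m}x\circ\theta_{j\delta},\qquad x'=x\circ\theta_{t'}=\gamma_t\theta_{t'-t},
\]
and similarly for $\sY$ and $y'(s)=\gamma_{t'}\phi_s$. The identity matrices form unitaries $\sigma,\sigma'$. For each $n$, apply Lemma~\ref{SI}(1) to the constant sequences with values $x_n$ and $y_n$, and let $v_n$ be a term of the resulting tracial unitary. If these terms are accurate enough, then $v=(v_n)$ and $V=(v_n\otimes1_{m_n-1})$ are tracial unitaries.

Now join $x'$ to $y'$ by the three paths
\[
\gamma_t\theta_r\quad(t'-t\ge r\ge0),\qquad\gamma_{t+r}\quad(0\le r\le t'-t),\qquad\gamma_{t'}\phi_{rs}\quad(0\le r\le1).
\]
Sample each in steps of length $\delta$, with a shorter last step. Consecutive homomorphisms are asymptotically equal on each $b\in B$. By \eqref{decay}, their direct sum multiplies traces by $O(e^{-\beta_0t}/\delta)$, so it is null. Let $\sn$ be the sum of the interior terms. The identity matrices form a unitary $x'\oplus\sn\to\sn\oplus y'$, and Proposition~\ref{swindle} applies.
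\end{proof}

\begin{remark}\label{unitaries}
If $B$ is stable, then $C$ lies in the closure of the invertible elements of $\tilde C$ \cite{BRTTW}. So each $v\in C_\omega$ equals $u|v|$ for a unitary $u\in(\tilde C)_\omega$. After cutting down by an approximate unit, it follows that the unitary morphisms in Theorems~\ref{cocycles} and~\ref{wave} are represented by unitaries in $\tilde C$.
\end{remark}

\section{Classification of flows}

In this section $B$ is stable. The flows on $B$ form a metrizable space, under pointwise norm convergence uniformly for $|t|\le1$. A \emph{perturbation} of $\gamma$ is a flow $\gamma^w=\Ad w\circ\gamma$, where $w$ is a norm-continuous cocycle in $1+B$. Perturbation preserves the action on traces, equivariant $\ZZ$-stability and the Rokhlin property.

Write $\gamma\sim\theta$ if there are continuous unitary paths $u^n:[0,1]\to1+B$ with $\Ad u^n_s\circ\gamma_s\to\theta_s$, uniformly in $s$. This is an equivalence relation, and $\gamma^w\sim\gamma$. The construction in the next proof is adapted from \cite{Ki,Sz}.

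\begin{lemma}\label{perturb}
Let $\gamma$ be contracting, equivariantly $\ZZ$-stable and Rokhlin.
\begin{enumerate}
\item If $\gamma\sim\theta$, then $\theta$ is a limit of perturbations of $\gamma$.
\item Let $\FF\subset B$ be compact and $\eps>0$. If a perturbation $\gamma^w$ is close enough to $\gamma$, there is a unitary $u\in\tilde B$ such that, for $b\in\FF$ and $|t|\le1$,
\[
\|[u,b]\|<\eps,\qquad\|(u^*w_t\gamma_t(u)-1)b\|<\eps.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given a continuous unitary path $u:[0,1]\to1+B$ with $u_0=1$, extend it to $\R$ by $u_{s+1}=u_s\gamma_s(u_1)$. Then
\[
W_t(s)=u_s\gamma_t(u_{s-t}^*)
\]
is periodic in $s$, and is a norm-continuous cocycle for $C(\R/\Z,B)$. It depends continuously on $u$, and
\begin{equation}\label{induced}
\Ad W_t(s)\circ\gamma_t=(\Ad u_s\circ\gamma_s)\circ(\Ad u_{s-t}\circ\gamma_{s-t})^{-1}.
\end{equation}
Approximate $W$ uniformly on $[-1,1]$ by a differentiable cocycle, map its generator into $B_{\omega,\gamma}$ by the Rokhlin property, and lift to a bounded sequence of self-adjoint elements. These generate $\gamma$-cocycles. By the Dyson series, they represent the image of $W_t$ as accurately as we like, uniformly for $|t|\le1$.

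(1) Replacing $u^n_s$ by $u_0^{n*}u^n_s$, we may assume $u_0^n=1$. The convergence $\Ad u_s^n\circ\gamma_s\to\theta_s$ then extends to compact subsets of $\R$. So \eqref{induced} tends to $\theta_t$, and the cocycles just constructed give the perturbations.

(2) Let $\gamma^{w^n}\to\gamma$. Apply the construction to the paths $s\mapsto w^n_{rs}$, for $r\in[0,1]$. We get $W=1$ for $r=0$ and $W=w^n$ for $r=1$. By \eqref{induced}, these cocycles asymptotically commute with $B$, uniformly in $r$. For each $n$, subdivide $[0,1]$ finely and pass to $\gamma$-cocycles. This gives a chain from $1$ to $w^n$ as in Theorem~\ref{cocycles}. That theorem applies, by Theorems~\ref{rokhlin} and~\ref{convex}. Together with Remark~\ref{unitaries}, it gives the required unitary for some $n$. Hence there is no sequence of counterexamples to (2).
\end{proof}

\begin{theorem}\label{unique}
Let $\theta$ and $\gamma$ be contracting, equivariantly $\ZZ$-stable, uniformly simple flows on a separable, simple, nuclear, stable $C^*$-algebra $B$. If they induce the same flow on $T(B)$, then they are cocycle conjugate by an automorphism acting trivially on $K_*(B)$.
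\end{theorem}

\begin{proof}
Both flows are Rokhlin, by Theorem~\ref{rokhlin}.

\step1 We reduce to the case $\gamma\sim\theta$. By Theorem~\ref{wave} and Remark~\ref{unitaries}, for large $t\le t'$ there is a continuous unitary path with
\begin{equation}\label{cauchy}
\Ad u_s\circ\phi_{t'+s}\approx\phi_t\qquad(0\le s\le1),
\end{equation}
to any given accuracy on any given finite set. The same holds for $\phi_t^{-1}=\theta_t\gamma_{-t}$. So the classes of $\phi_n$ in the Polish group $\Aut(B)/\overline{\mathrm{Inn}}(B)$ form a Cauchy sequence for the two-sided uniformity, and hence converge. The quotient map is open, so $\Ad v_n\circ\phi_n\to\sigma$ for some unitaries $v_n\in\tilde B$ and some $\sigma\in\Aut(B)$. This $\sigma$ acts trivially on $K$-theory and on traces.

Now $\gamma_s\sigma\theta_{-s}$ is the limit of $\Ad\gamma_s(v_n)\circ\phi_{n+s}$, uniformly for $s\in[0,1]$. With \eqref{cauchy} for $t=t'=n$, this shows that $\sigma^{-1}\gamma\sigma\sim\theta$. We replace $\gamma$ by $\sigma^{-1}\gamma\sigma$.

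\step2 We intertwine as in \cite{EK}. Let $(b_j)$ be dense in $B$, and put $\theta^0=\theta$, $\theta^1=\gamma$. We construct perturbations $\theta^{n+2}=(\theta^n)^{w^n}$, unitaries $U_n$ and cocycles $C^n$ with
\[
\theta_t^n=\Ad U_n\circ\Ad C^n_t\circ\theta_t^{i}\circ\Ad U_n^*,\qquad i\in\{0,1\},\quad i\equiv n\bmod2,
\]
starting with $U_0=U_1=C^0=C^1=1$. Once $\theta^n,U_n,C^n$ are known, let
\[
\FF_n=\{b_j,\ U_nb_jU_n^*,\ U_nb_j,\ U_nC_t^nb_j:j\le n,\ |t|\le1\}.
\]
Choose $\eta_n\le\eta_{n-1}/2$ so that Lemma~\ref{perturb}(2), for $\FF_n$ and $2^{-n}$, applies within distance $2\eta_n$ of $\theta^n$.

By Lemma~\ref{perturb}(1), we can choose $w^n$ so that $\theta^{n+2}$ is within $\eta_{n+1}$ of $\theta^{n+1}$. For $n\ge1$ it is then within $2\eta_n$ of $\theta^n$, and we let $u_n$ be the unitary from Lemma~\ref{perturb}(2). Let $u_0=1$. Put
\[
c_t^n=u_n^*w_t^n\theta^n_t(u_n),\qquad U_{n+2}=u_nU_n,\qquad C_t^{n+2}=U_n^*c_t^nU_nC_t^n.
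\]
By the choice of $\FF_n$, along each parity $\Ad U_n$ and $\Ad U_n^*$ converge pointwise, and $C_t^n$ converges strictly, uniformly for $|t|\le1$. The limits are approximately inner automorphisms and cocycles. Since $\eta_n\to0$, the even and odd flows have the same limit. This limit is cocycle conjugate to both $\theta$ and $\gamma$.
\end{proof}

So far the UCT has not been used. We now need the theorem of Gong and Lin \cite{GL2,GL3} (see also \cite[Section~5]{GLN}), in the following form. Consider the stable, separable, simple, nuclear, $\ZZ$-stable algebras in the UCT class for which $T(B)\neq\{0\}$ pairs trivially with $K_0(B)$. Every isomorphism between the triples $(K_0,K_1,T)$ of two such algebras is induced by an isomorphism. Moreover, any two countable abelian groups and any cone with a metrizable Choquet simplex as base occur.

\begin{theorem}\label{main}
Let $\alpha^1,\alpha^2$ be regular flows on unital UCT Kirchberg algebras $A_1,A_2$. They are cocycle conjugate if and only if
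\[
(K_0(A_1),[1],K_1(A_1))\cong(K_0(A_2),[1],K_1(A_2))
\]
and their trace flows are conjugate by an isomorphism of topological cones.
\end{theorem}

\begin{proof}
Cocycle conjugate flows have conjugate duals, which proves necessity.

For the converse, let $B_i=(A_i\rtimes\R)\otimes\KK$, with the stabilized dual flow $\theta^i$. This flow is contracting (Example~\ref{dual}) and equivariantly $\ZZ$-stable. The Rokhlin property survives stabilization, so $\theta^i$ is uniformly simple by Theorem~\ref{rokhlin}. Takai duality and the Thom isomorphism \cite{Co2} for $\theta^i$ identify $K_{*+1}(B_i)$ with $K_*(A_i)$.

By the theorem of Gong and Lin, the given isomorphisms of $K$-groups and cones are induced by an isomorphism $B_1\to B_2$. By Theorem~\ref{unique}, there is a cocycle conjugacy from $\theta^1$ to $\theta^2$ with the same effect on $K$-theory. Taking crossed products, we get an isomorphism $\Gamma:A_1\otimes\KK\to A_2\otimes\KK$ and a cocycle $W$ with
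\[
\Gamma\circ(\alpha_t^1\otimes\id)\circ\Gamma^{-1}=\Ad W_t\circ(\alpha_t^2\otimes\id).
\]
By naturality of the Thom isomorphism, $[\Gamma(1\otimes e_{11})]=[1\otimes e_{11}]$. As $A_2$ is purely infinite and simple, there is $v$ with $v^*v=\Gamma(1\otimes e_{11})$ and $vv^*=1\otimes e_{11}$. The isomorphism $a\mapsto v\Gamma(a\otimes e_{11})v^*$ and the cocycle $vW_t(\alpha_t^2\otimes\id)(v^*)$ give the cocycle conjugacy.
\end{proof}

The \emph{KMS bundle} of $\alpha$ is the space $S$ of pairs $(\beta,\varphi)$ with $\varphi$ a KMS$_\beta$ state. An isomorphism of such bundles is a homeomorphism which preserves $\beta$ and is affine on fibers.

\begin{corollary}\label{bundle}
Let $\alpha^1,\alpha^2$ be regular flows on a unital UCT Kirchberg algebra, whose trace flows fix every extreme ray. If their KMS bundles are isomorphic, then they are cocycle conjugate.
\end{corollary}

\begin{proof}
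The bundle $S$ is compact, because the trace flow has at most exponential growth. Restrict the continuous linear functions on the cone to the traces \eqref{kms}. These traces meet every extreme ray, so we get an order isomorphism onto a closed subspace of the continuous, fiberwise affine functions on $S$. The flow becomes multiplication by $e^{-\beta t}$, so the subspace is a module over the continuous functions of $\beta$. By \eqref{kms} it contains the functions $(\beta,\varphi)\mapsto\varphi(a)$ for $a=a^*$, and a partition of unity in $\beta$ shows that it is everything. Thus $S$ determines the trace flow.
\end{proof}

\section{Flows on Cuntz--Pimsner algebras and topological graphs}

Let $X$ be a separable $C^*$-correspondence over a separable nuclear algebra $D$, with an injective nondegenerate left action by compact operators. Let $c\in\mathcal L(X)$ commute with the left action, with $0<c_-\le c\le c_+$ for some constants. Write $k$ for the canonical maps $X^{\otimes n}\to\OO_X$. The \emph{quasi-free flow} $\alpha$ fixes $D$ and sends $k(\xi)$ to $k(e^{isc}\xi)$ for $\xi\in X$. Put $B=\OO_X\rtimes_\alpha\R$, with $H$ and $\theta$ as in Example~\ref{dual}. For the moment $B$ need not be simple.

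We approximate $B$ using the Fock module $F=\bigoplus_{n\ge0}X^{\otimes n}$, in the spirit of \cite{WZ}, but cutting by energy instead of length. Let $L$ be the generator of $\bigoplus_n(e^{isc})^{\otimes n}$. For $h\in\R$, the assignment $H\mapsto L+h$ extends the Fock representation to a homomorphism $\pi_h:\mathcal T_X\rtimes\R\to\KK(F)$, and $\pi_h\circ\theta_t=\pi_{h+t}$. Write $\bar b\in B$ for the image of $b\in\mathcal T_X\rtimes\R$. Since $\OO_X=\mathcal T_X/\KK(F)$ \cite{Ka}, and $\pi_h\to0$ on $\KK(F)\rtimes\R$ as $h\to-\infty$, we have
\begin{equation}\label{fock1}
\limsup_{h\to-\infty}\|\pi_h(b)\|\le\|\bar b\|.
\end{equation}

Let $I$ be an open interval of length less than $c_-$. If $\xi,\eta$ are tensors of different lengths, then the $\alpha$-spectrum of $k(\xi)^*k(\eta)$ misses $(-c_-,c_-)$. So there is a homomorphism
\[
j:C_0(I,\KK(F))\to B,\qquad j\bigl(g\otimes\xi\langle\eta,\cdot\rangle\bigr)=k(\xi)g(H)k(\eta)^*,
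\]
and $\theta_t(j(g\otimes Y))=j(g(\cdot+t)\otimes Y)$. Write $\pi(b)$ for $h\mapsto\pi_h(b)$. As $I$ moves to $-\infty$,
\begin{equation}\label{fock2}
\|\bar b\,j(Y)-j(\pi(b)Y)\|\le o(1)\|Y\|.
\end{equation}
Indeed, suppose that $b$ is a monomial times $g(H)$ with $g\in C_c(\R)$. For $h\in I$ the operator $g(L+h)$ is eventually supported on long tensors, and then the two terms are equal. Such $b$ span a dense subspace.

Finally, let $g_l$ be finitely many continuous nonnegative functions with supports shorter than $c_-$ and $\sum g_l^2\ge1$ on $[-c_+,0]$. Put $g_{l,R}=g_l(\cdot+R)$. As $R\to\infty$,
\begin{equation}\label{fock3}
\bar b^*\bar b\le\sum_lj\bigl(g_{l,R}^2\,\pi(b^*b)\bigr)+o(1).
\end{equation}
To see this, let $L_n\in M(\OO_X)$ be the image of $L|_{X^{\otimes n}}$, and put $H_n=H-L_n$. These operators commute, $H_0=H$, and $c_-\le H_n-H_{n+1}\le c_+$. Also $g(H_n)k(\xi)=k(\xi)g(H)$ for $\xi\in X^{\otimes n}$, so $j(g\otimes1)=\sum_ng(H_n)$ in $B^{**}$. A sequence which starts above $-R$ and decreases by such steps must visit $[-R-c_+,-R]$. Hence $\sum_lj(g_{l,R}^2\otimes1)\ge1_{[-R,\infty)}(H)$, and \eqref{fock3} follows from \eqref{fock2}.

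\begin{theorem}\label{quasifree}
If $B=\OO_X\rtimes_\alpha\R$ is simple and $\ZZ$-stable, with $T(B)\ne\{0\}$, then the dual flow is uniformly simple.
\end{theorem}

\begin{proof}
Let $(\bar f_n)\in B_{\omega,\theta}$ be tracially full, and let $b\in\mathcal T_X\rtimes\R$ and $\eps>0$. By Lemma~\ref{comparison}, there are finitely many bounded sequences $(\bar r_{i,n})$ with $\|\sum_i\bar r_{i,n}^*\bar f_n\bar r_{i,n}-\bar b^*\bar b\|<\eps$ along $\omega$.

Choose $g_l\le1$ as above, supported within $\eta$ of points $h_l$. We can do this so that they fall into $M$ classes, each with disjoint supports inside one interval shorter than $c_-$, where $M$ is independent of $\eta$. Put
\[
s_{i,l,n}=j\bigl(g_{l,R_n}\otimes\pi_{h_l-R_n}(r_{i,n})\bigr).
\]
The flow only translates the first factor, so these sequences lie in $B_{\omega,\theta}$ for any choice of $R_n$.

Take $\eta$ small in terms of $\eps$, the number and norms of the $\bar r_i$, and the moduli of continuity of $(\bar f_n)$ and $\bar b$. Then take each $R_n$ large. By \eqref{fock1}, for $h$ in the support of $g_{l,R_n}$,
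\[
\Bigl\|\sum_i\pi_{h_l-R_n}(r_{i,n})^*\pi_h(f_n)\pi_{h_l-R_n}(r_{i,n})-\pi_h(b^*b)\Bigr\|<2\eps
\]
along $\omega$. Now \eqref{fock2} and \eqref{fock3} give $\bar b^*\bar b\le\sum_{i,l}s_{i,l}^*\bar fs_{i,l}+2M\eps$ in $B_{\omega,\theta}$. Since $\eps$ was arbitrary, $\bar b$ lies in the closed ideal generated by $\bar f$.
\end{proof}

\begin{corollary}\label{graphs}
Let $E$ be a topological graph with $E^0,E^1$ compact and metrizable and $r,s$ surjective, and let $c:E^1\to(0,\infty)$ be continuous. Suppose that $C^*(E)$ is simple and purely infinite, and that $C^*(E\times_c\R)$ is simple. Then $\alpha^c\otimes\id_\ZZ$ is regular. Two such flows are cocycle conjugate if and only if the graph algebras are isomorphic and the translation flows on the cones $T(C^*(E\times_c\R))$ are conjugate.
\end{corollary}

\begin{proof}
We have $C^*(E)\rtimes_{\alpha^c}\R\cong C^*(E\times_c\R)$, with the dual flow given by translation \cite{DKQ}, and $C^*(E)$ is nuclear and satisfies the UCT \cite{Ka}. By \cite{LN}, KMS$_\beta$ states exist exactly when some probability measure on $E^0$ is fixed by the adjoint of\[
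(\mathcal L_\beta f)(v)=\sum_{s(e)=v}e^{-\beta c(e)}f(r(e)).
\]
For $\beta<0$ this is impossible, since $\mathcal L_\beta1>1$, and $\beta=0$ is excluded by pure infiniteness. The spectral radius of $\mathcal L_\beta$ is continuous in $\beta$, is at least $1$ at $0$, and tends to $0$ at $+\infty$. Where it equals $1$, Krein's theorem gives a fixed measure. Apply Theorem~\ref{quasifree} to the graph correspondence tensored with $\ZZ$, and then Theorem~\ref{main}.
\end{proof}

\begin{theorem}\label{range}
Let $\vartheta$ be a contracting flow on a nonzero cone $T$ with a metrizable Choquet simplex as base. Every unital UCT Kirchberg algebra $A$ has a regular flow with trace flow $(T,\vartheta)$.
\end{theorem}

\begin{proof}
By the theorem of Gong and Lin, there is a stable algebra $D$ in their class with $T(D)=T$ and $K_*(D)=\bigoplus_\Z K_*(A)$. Let $u$ be the bilateral shift on this group, and let $m$ act on consecutive disjoint pairs of coordinates by $\left(\begin{smallmatrix}0&-1\\1&1\end{smallmatrix}\right)$. Note that $1-m=m^{-1}$. Put $c_1=1$ and $c_2=\sqrt2$, and choose $\rho_1,\rho_2\in\Aut(D)$ with
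\[
\rho_{1*}=m,\qquad\rho_{2*}=m^{-1}u,\qquad\sigma\circ\rho_i=\tfrac12\vartheta_{-c_i}\sigma\quad(\sigma\in T).
\]
Replace $D$ and $\rho_i$ by $D\otimes\ZZ$ and $\rho_i\otimes\id$. Let $X=D\oplus D$, with left action $\rho_1\oplus\rho_2$ and $c=c_1\oplus c_2$. There are isometries $S_1,S_2\in M(\OO_X)$ such that, in $B=\OO_X\rtimes\R$,
\begin{equation}\label{relation}
dg(H)=\sum_iS_i\rho_i(d)g(H+c_i)S_i^*\qquad(d\in D,\ g\in C_0(\R)).
\end{equation}

\step1 \emph{$B$ is simple.} If a quotient map $Q$ is injective on $D\otimes C_0(\R)$, then it is isometric on the range of every $j$. By \eqref{fock2} and \eqref{fock3}, $\|\bar b\|^2$ is at most a fixed multiple of $\|Q(\bar b)\|^2$, so $Q$ is injective. Thus a nonzero ideal meets $D\otimes C_0(\R)$ in $D\otimes C_0(U)$ for a nonempty open $U$. By \eqref{relation}, $h\in U$ if and only if both $h-c_1$ and $h-c_2$ are in $U$. Since $c_2/c_1$ is irrational, $U$ contains a left half-line, and then $U=\R$.

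\step2 \emph{The trace flow is $(T,\vartheta)$.} A trace on $B$ vanishes on $S_\mu dg(H)S_\nu^*$ for words $\mu\ne\nu$ and $g\in C_c(\R)$, $d\in\Ped(D)$. Indeed, $S_\nu^*S_\mu$ is either zero or an eigenvector of $\alpha$ with nonzero eigenvalue, and we can split $g$ into functions with small supports. As in \cite{LN}, the traces on $B$ therefore correspond to the traces on $D\otimes C_0(\R)$ compatible with \eqref{relation}. These are the $T$-valued Radon measures $\lambda$ on $\R$ with
\[
\lambda(g)=\tfrac12\sum_i\vartheta_{-c_i}\lambda(g(\cdot+c_i)).
\]
Equivalently, $d\lambda'(h)=\vartheta_h\,d\lambda(h)$ satisfies $\lambda'(g)=\frac12\sum_i\lambda'(g(\cdot+c_i))$. By Deny's theorem \cite{De}, the positive scalar solutions are mixtures of the measures $e^{\beta h}dh$ with $e^{-\beta c_1}+e^{-\beta c_2}=2$, so they are multiples of Lebesgue measure. Hence $d\lambda(h)=\vartheta_{-h}\sigma\,dh$ for a unique $\sigma\in T$. Composing with $\theta_t$ replaces $\sigma$ by $\vartheta_t\sigma$.

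\step3 By Theorems~\ref{quasifree} and~\ref{rokhlin}, $\theta$ is Rokhlin. The Rokhlin unitaries approximately implement the flow dual to $\theta$, so that flow fixes every ideal of $B\rtimes\R$. Since $B$ is simple, so is $\OO_X$. A nonzero densely defined trace on $\OO_X$ would give $0\neq\sigma\in T$ with $\sigma=\frac12(\vartheta_{-c_1}+\vartheta_{-c_2})\sigma$. Iterating this contradicts contraction. Being $\ZZ$-stable, $\OO_X$ is therefore purely infinite \cite{Ro}. It is nuclear and satisfies the UCT. The map $1-\rho_{1*}-\rho_{2*}=m^{-1}(1-u)$ is injective with cokernel $K_*(A)$, so Pimsner's exact sequence \cite{Ka} gives $K_*(\OO_X)\cong K_*(A)$.

By the Kirchberg--Phillips theorem, $A\cong p\OO_Xp\otimes\ZZ$ for a projection $p$. We may take $p$ smooth, and then an inner perturbation of $\alpha$ fixes it. Restrict this flow to $p\OO_Xp$ and tensor with $\id_\ZZ$. The dual flow is the restriction of $\theta\otimes\id_\ZZ$ to an invariant full corner of $B\otimes\ZZ$. It is Rokhlin, hence uniformly simple, and it induces $\vartheta$ on traces. As in Example~\ref{dual}, KMS states exist and all have $\beta>0$.
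\end{proof}

\begin{example}
Let $Y\subset(0,\infty)$ be compact and nonempty, let $T$ be the cone of finite measures on $Y$, and let $\vartheta_t$ be multiplication by $\beta\mapsto e^{-\beta t}$. We get a regular flow on $A$ with exactly one KMS$_\beta$ state for $\beta\in Y$, and none for other $\beta$. By Corollary~\ref{bundle}, it is the only such regular flow whose trace flow fixes every extreme ray.

Now let $Y$ be any nonempty compact metric space with a continuous flow, and put $\vartheta_t\lambda=e^{-t}\,t_*\lambda$. All KMS states occur at $\beta=1$, and they correspond to the invariant probability measures on $Y$. An isomorphism between cones of measures is a weighted homeomorphism. So two of the resulting flows on $A$ are cocycle conjugate if and only if the flows on the compact spaces are topologically conjugate. In particular, the KMS bundle alone is not a complete invariant, even when it is a single point.
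\end{example}

\begin{remark}
Three questions are left open here. We do not know whether uniform simplicity follows from the other conditions in Definition~\ref{regular}. We have not shown that the factor $\id_\ZZ$ can be omitted in Corollary~\ref{graphs}. Finally, reversing time covers flows whose KMS states all have $\beta<0$, but our swindle does not apply when both signs occur.
\end{remark}

\appendix

\section{Ultraproducts}

By a \emph{diagonal argument} we mean Kirchberg's $\eps$-test \cite[Lemma~A.1]{Kir}: countably many conditions of the form $\lim_\omega f^{(k)}_n(a_n)=0$ can be met exactly if any finitely many of them can be met to within any $\eps$. Nullity, commutation and invariance are all expressed by such conditions.

\begin{lemma}\label{comparison}
Let $B$ be $\ZZ$-stable and let $f$ be tracially full. In $\prod_\omega M_{k_n}(C)$, every null positive element is a limit of elements $r^*fr$. If $f\in B_\omega$, then the closed ideal generated by $f$ contains $B$.
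\end{lemma}

\begin{proof}
The algebra $M_{k_n}(C)$ is exact and $\ZZ$-stable, so it has strict comparison by traces \cite{Ro,ERS}. Its densely defined traces are integrals of traces of the fibers. The dimensions of $(f_n-\delta)_+$ are bounded below along $\omega$, for some $\delta>0$. So if $e$ is null, then $(e_n-\eps)_+$ is Cuntz subequivalent to $(f_n-\delta)_+$. If $b\in B_+$, then $(b-\eps)_+$ is subequivalent to a fixed multiple of $(f_n-\delta)_+$. The elements implementing these relations with $f_n$ can be taken of norm $O(\delta^{-1/2})$.
\end{proof}

\begin{lemma}\label{units}
Given countably many null elements of $B_{\omega,\theta}$, there is a null, invariant positive contraction in $B_{\omega,\theta}\cap B'$ which is a two-sided unit for them.
\end{lemma}

\begin{proof}
Take the separable invariant algebra generated by $B$ and these elements, and a quasicentral approximate unit for its null ideal. Average it over long time intervals and apply a diagonal argument.
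\end{proof}

The next lemma is the excision argument of \cite{MS}.

\begin{lemma}\label{excision}
Let $B$ be nonelementary, let $\FF\subset B$ be compact, and let $\eps>0$. There are finitely many $c_i,d_i\in B$, and positive contractions $a$, $a_0\ne0$, $c$ in $\Ped(B)$ with $aa_0=a_0$, having the following property. Let $x,y$ be homomorphisms from $B$ to a $C^*$-algebra, and let $e$ be a positive contraction commuting with $x(B)$. Let $(r_l)$ be a finite family with $y(a)r_l=r_l$ and with $\sum r_l^*r_l$ close enough to $x(c)e$. Then $s_l=\sum_iy(d_i)r_lx(c_i)$ satisfy
\[
\sum_ls_l^*s_l\le e+\eps,\qquad\Bigl\|\sum_ls_l^*y(b)s_l-x(b)e\Bigr\|<\eps\quad(b\in\FF).
\]
\end{lemma}

\begin{proof}
Fix a pure state $\lambda$. Its representation is faithful and contains no nonzero compact operators. By nuclearity, Glimm's lemma and Kadison transitivity, there are $c_i,d_i$ with
\[
\sum_{i,j}\lambda(d_i^*bd_j)c_i^*c_j\approx b\quad(b\in\FF),\qquad\sum_{i,j}\lambda(d_i^*d_j)c_i^*c_j\le1.
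\]
After a small change, $cc_i=c_i$ for some $c$ as in the statement. Choose $a$ by \cite{AAP} so that $aba\approx\lambda(b)a^2$ for $b\in d_i^*(\FF\cup\{1\})d_j$. By functional calculus we may assume that $a$ is a unit for some $a_0\neq0$. Then $\sum_lr_l^*y(b)r_l\approx\lambda(b)x(c)e$ for these $b$, and both estimates follow.
\end{proof}

\begin{lemma}\label{circular}
Let $\theta$ be an equivariantly $\ZZ$-stable flow on $B$, possibly trivial.
\begin{enumerate}
\item There are unital homomorphisms $\kappa_m:\ZZ\to M(B)$ with $[\kappa_m(z),b]\to0$ and $(\theta_t(\kappa_m(z))-\kappa_m(z))b\to0$, uniformly for $|t|\le1$.
\item Let $\ell_i,\ell_i'$, $i\ge1$, be isometries with mutually orthogonal ranges, and let $\mathcal S$ be the unital $C^*$-algebra generated by the circular elements $c_i=\ell_i+\ell_i'^*$. The inclusion $B\subset B_{\omega,\theta}$ extends to a homomorphism of $B\otimes\mathcal S$ which is equivariant for $\theta\otimes\id$.
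\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use a central sequence of unital endomorphisms of $\ZZ$. The algebra $\mathcal S$ is generated by a free semicircular system, so it embeds unitally in $\ZZ_\omega$ \cite[Section~4]{Oz}. Composing with $\kappa_m$ and reindexing gives (2), since $B$ is nuclear.
\end{proof}

\begin{thebibliography}{BRTTW}
\bibitem[AAP]{AAP} C. A. Akemann, J. Anderson and G. K. Pedersen, \emph{Excising states of $C^*$-algebras}, Canad. J. Math. \textbf{38} (1986).
\bibitem[BRTTW]{BRTTW} B. Blackadar, L. Robert, A. Tikuisis, A. Toms and W. Winter, \emph{An algebraic approach to the radius of comparison}, Trans. Amer. Math. Soc. \textbf{364} (2012).
\bibitem[BEK]{BEK} O. Bratteli, G. A. Elliott and A. Kishimoto, \emph{The temperature state space of a $C^*$-dynamical system, II}, Ann. of Math. \textbf{123} (1986).
\bibitem[Co1]{Co1} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976).
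\bibitem[Co2]{Co2} A. Connes, \emph{An analogue of the Thom isomorphism for crossed products of a $C^*$-algebra by an action of $\R$}, Adv. Math. \textbf{39} (1981).
\bibitem[DKQ]{DKQ} V. Deaconu, A. Kumjian and J. Quigg, \emph{Group actions on topological graphs}, arXiv:1007.2616.
\bibitem[De]{De} J. Deny, \emph{Sur l'\'equation de convolution $\mu=\mu*\sigma$}, S\'eminaire Brelot--Choquet--Deny \textbf{4} (1959--60).
\bibitem[ERS]{ERS} G. A. Elliott, L. Robert and L. Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. \textbf{133} (2011).
\bibitem[ET]{ET} G. A. Elliott and K. Thomsen, \emph{The bundle of KMS state spaces for flows on a unital $C^*$-algebra}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{43} (2021).
\bibitem[EK]{EK} D. E. Evans and A. Kishimoto, \emph{Trace scaling automorphisms of certain stable AF algebras}, Hokkaido Math. J. \textbf{26} (1997).
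\bibitem[GL1]{GL2} G. Gong and H. Lin, \emph{On classification of simple non-unital amenable $C^*$-algebras, II}, arXiv:1702.01073.
\bibitem[GL2]{GL3} G. Gong and H. Lin, \emph{On classification of non-unital amenable simple $C^*$-algebras, III, the range and the reduction}, arXiv:2010.01788.
\bibitem[GLN]{GLN} G. Gong, H. Lin and Z. Niu, \emph{A review of the Elliott program of classification of simple amenable $C^*$-algebras}, arXiv:2311.14238.
\bibitem[Ha]{Ha} U. Haagerup, \emph{Connes' bicentralizer problem and uniqueness of the injective factor of type} III$_1$, Acta Math. \textbf{158} (1987).
\bibitem[HT]{HT} U. Haagerup and S. Thorbj\o rnsen, \emph{Random matrices and $K$-theory for exact $C^*$-algebras}, Doc. Math. \textbf{4} (1999).
\bibitem[HZ]{HZ} U. Haagerup and L. Zsid\'o, \emph{Sur la propri\'et\'e de Dixmier pour les $C^*$-alg\`ebres}, C. R. Acad. Sci. Paris \textbf{298} (1984).
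\bibitem[Ka]{Ka} T. Katsura, \emph{On $C^*$-algebras associated with $C^*$-correspondences}, J. Funct. Anal. \textbf{217} (2004).
\bibitem[Kir]{Kir} E. Kirchberg, \emph{Central sequences in $C^*$-algebras and strongly purely infinite algebras}, Abel Symp. \textbf{1}, Springer, 2006.
\bibitem[Ki]{Ki} A. Kishimoto, \emph{A Rohlin property for one-parameter automorphism groups}, Comm. Math. Phys. \textbf{179} (1996).
\bibitem[KK]{KK} A. Kishimoto and A. Kumjian, \emph{Simple stably projectionless $C^*$-algebras arising as crossed products}, Canad. J. Math. \textbf{48} (1996).
\bibitem[Kr]{Kr} W. Krieger, \emph{On ergodic flows and the isomorphism of factors}, Math. Ann. \textbf{223} (1976).
\bibitem[Ku]{Ku} I. Kubo, \emph{Quasi-flows}, Nagoya Math. J. \textbf{35} (1969).
\bibitem[LN]{LN} M. Laca and S. Neshveyev, \emph{KMS states of quasi-free dynamics on Pimsner algebras}, J. Funct. Anal. \textbf{211} (2004).
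\bibitem[MS]{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\ZZ$-absorption of nuclear $C^*$-algebras}, Acta Math. \textbf{209} (2012).
\bibitem[Ne]{Ne} R. Neagu, \emph{Generic classification of the quasi-free flows on the Cuntz algebra $\OO_2$}, arXiv:2509.00829.
\bibitem[Oz]{Oz} N. Ozawa, \emph{Amenability for unitary groups of simple monotracial $C^*$-algebras}, arXiv:2307.08267.
\bibitem[Ro]{Ro} M. R\o rdam, \emph{The stable and the real rank of $\ZZ$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004).
\bibitem[Sc]{Sc} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. \textbf{192} (2020).
\bibitem[STW]{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.
\bibitem[Sz]{Sz} G. Szab\'o, \emph{The classification of Rokhlin flows on $C^*$-algebras}, Comm. Math. Phys. \textbf{382} (2021).
\bibitem[Ta]{Ta} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.
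\bibitem[Th]{Th} K. Thomsen, \emph{An introduction to KMS weights}, arXiv:2204.01125.
\bibitem[WZ]{WZ} W. Winter and J. Zacharias, \emph{The nuclear dimension of $C^*$-algebras}, Adv. Math. \textbf{224} (2010).
\end{thebibliography}

\end{document}
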